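\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\om}{\omega}
\newcommand{\en}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\dist}{{\rm dist}}
\newcommand{\supp}{{\rm supp}\,}
\newtheorem{Th}{Theorem}
\newtheorem{Lm}{Lemma}
\newtheorem{Prop}{Proposition}

\begin{document}
\title{Dissipation and Non-Uniqueness in 2-D Transport\\ with Measure Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Transport by an incompressible plane flow is known to be well-posed when the vorticity is integrable. Whether this remains true when the vorticity is a finite measure has been an open question. We answer it in the negative. Starting from the filtered balance equations, we show that the dissipation defect of any bounded scalar is dominated by the singular part of the vorticity. We then construct a flow and a bounded scalar whose defect is a positive constant times the vorticity. This vorticity is nonnegative, has unit mass and compact support, and has locally finite kinetic energy. Uniqueness of bounded solutions, well-posedness of measure-preserving Lagrangian flows, and compactness of smooth flows all fail in this class.
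\end{abstract}

\section{Introduction}

In two dimensions the roughness of an incompressible flow is naturally measured by its vorticity. Let $u=K*\om$, with $K$ the Biot-Savart kernel, and let $\theta$ be a bounded distributional solution of
\begin{equation}\partial_t\theta+\nabla\cdot(u\theta)=0.\label{tr}\end{equation}
For a smooth function $h$, define the defect $Z_h(\theta)$ by
\begin{equation}\partial_th(\theta)+\nabla\cdot[u\,h(\theta)]=-Z_h(\theta).\label{bal}\end{equation}
Eyink \cite{Ey}, following Duchon and Robert \cite{DR}, studied this defect for the vorticity of an Euler solution. He identified it as the limit of a flux through length-scales, and used the commutator estimate of DiPerna and Lions \cite{DL} to show that it vanishes under suitable $L^p$ bounds. He proposed that dissipation should be sought instead where each octave of scales obeys the same bound while the sum over octaves diverges, and he linked it there to non-uniqueness of trajectories. We apply this idea to a different problem, the linear equation (\ref{tr}) with $\om$ a finite measure. In this case every octave of $\nabla u$ is bounded in $L^1$, but $\nabla u$ need not be a measure.

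The positive theory stops just short of this class. Ambrosio \cite{Am} treated $u\in L^1_tBV_x$. Bouchut and Crippa \cite{BC} proved existence, uniqueness and compactness of Lagrangian flows for $\om\in L^1_{t,x}$ and left open the case of measures. Uniqueness for (\ref{tr}) with $\om\in L^1_{t,x}$ is proved in \cite{CNSS}. Nguyen \cite{Ng} reached singular integrals of $BV$ fields. The remaining case is of interest because it contains the vortex-sheet solutions of Delort \cite{De}. Uniqueness is known in it for bounded steady fields \cite{ABC1,ABC2} and for a point vortex moving on a Lipschitz path \cite{LM}.

The known counterexamples do not decide the question. For general singular integrals of measures uniqueness fails, by an example from \cite{DL} (see \cite{Ng}), but the curl of that field is not a measure. The mixers of Aizenman \cite{Ai} and Depauw \cite{Dep} spend a fixed amount of vorticity on each of infinitely many scales. Bou-Rabee and Cooperman \cite{BRC} have recently disproved Bressan's conjecture by mixing to scale $\en$ at a $BV$ cost of order $\log(1/\en)/\log\log(1/\en)$. This cost still diverges, as Ambrosio's theorem requires.

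We prove that {\it a flow whose vorticity is a probability measure can dissipate a bounded scalar completely in finite time}. Reversing time, uniqueness fails for (\ref{tr}). Section 2 contains three theorems and a description of the mechanism. The proofs are in Section 3.

\section{Statement of Results}

We begin with the calculation that suggests the construction. Let $\varphi\geq0$ be an even mollifier supported in the unit disc, and put $\theta_\en=\varphi_\en*\theta$ and $\sigma_\en=(u\theta)_\en-u_\en\theta_\en$. As in \cite{Ey},
\begin{equation}
\partial_th(\theta_\en)+\nabla\cdot[u_\en h(\theta_\en)+h'(\theta_\en)\sigma_\en]=-Z_{h,\en},
\qquad Z_{h,\en}:=-h''(\theta_\en)\nabla\theta_\en\cdot\sigma_\en.\label{filt}
\end{equation}
A unit of vorticity produces a strain whose integral over each dyadic annulus around it is of order one. The scalar in one annulus can carry a flux of order one through only a bounded number of octaves. Hence the flux per octave should be at most a constant times the circulation. Our first theorem confirms this.

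\begin{Th}
Let $\om_t$ be signed measures with $\int_0^T|\om_t|(\R^2)\,dt<\infty$, and let $\om_t^s$ be their singular parts. If $\theta$ is a bounded solution of (\ref{tr}) and $h\in C^2$, then $Z_h(\theta)=\lim_{\en\to0}Z_{h,\en}$ is a measure, and
$$|Z_h(\theta)|\leq C\|\theta\|_\infty^2\sup_{|v|\leq\|\theta\|_\infty}|h''(v)|\;|\om_t^s|\,dt .$$
\end{Th}

Thus a scalar can be destroyed only where the vorticity is singular, and at a rate limited by the circulation there. This suggests a vortex sheet which the fluid crosses at a rate proportional to the strength of the sheet.

For $0<\delta<1$, let ${\cal V}_\delta$ be the class of fields $u=K*\om$, on a finite time interval, for which the $\om_t$ are probability measures supported in $B(0,2)$ and
\begin{equation}\om_t(B(x,r))\leq Cr^{1-\delta}\label{morrey}\end{equation}
for all $x,r$ and almost all $t$. A dyadic decomposition of $K$ gives $u\in L^\infty_tL^p_{loc}$ for $p<1+1/\delta$. In particular the kinetic energy is locally bounded.

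\begin{Th}
For every $\delta\in(0,1)$ there are $\ka,T>0$, a field $u\in{\cal V}_\delta$ on $[0,T]$, and a compactly supported solution $\theta$ of (\ref{tr}) with values in $\{-1,0,1\}$, such that $\theta(T)=0$ and
\begin{equation}Z_h(\theta)=\ka\Big[\frac{h(1)+h(-1)}2-h(0)\Big]\,\om_t\,dt\label{main}\end{equation}
for all $h$. In particular $\|\theta(t)\|_2^2=\ka(T-t)$.
\end{Th}

The bound in Theorem 1 is therefore attained up to a constant. The class ${\cal V}_\delta$ is invariant under time reversal combined with a reflection of the plane. Hence {\it for some $u\in{\cal V}_\delta$, equation (\ref{tr}) has a nonzero bounded solution with zero initial data}.

The Lagrangian theory fails as well. By a {\it measure-preserving flow} we mean a measurable map $X(t,x)$ such that $X(\cdot,x)$ is an integral curve starting at $x$ for almost every $x$, and each $X(t,\cdot)$ preserves Lebesgue measure.

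\begin{Th}
Let $\delta\in(0,1)$.

(i) There is $u\in{\cal V}_\delta$ which has either no measure-preserving flow or a continuum of distinct ones.

(ii) There is a sequence of smooth fields in ${\cal V}_\delta$, with a common time interval and a common constant in (\ref{morrey}), such that the maps $x\mapsto X(\cdot,x)$ into continuous curves have no subsequence converging locally in measure.
\end{Th}

We build the time-reversed flow, in which a closed sheet emits fluid. The sheet carries small ripples on widely separated scales, each moving with the fluid just outside it. The ripples oscillate in a closed cycle. After a cycle the sheet has its old shape, but the fluid has undergone a second-order drift. We arrange these drifts to form a strongly chaotic standard map. Since the emission is slow, a pair of particles leaving the sheet is stretched on each scale by much more than the ratio of successive scales. No new vorticity is spent on any scale, because the ripples only redistribute the strength of the one sheet. The main analytical task is to show that this strength stays positive, however many scales are present.

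Several ingredients are borrowed. The drift is that of Taylor's swimming sheet \cite{Ta}, here in potential flow. Iterated corrugation of the boundary of a harmonic function is in the spirit of Wolff \cite{Wo}, and our positivity argument is an improvement of flatness, as in two-phase free boundary problems \cite{Ca}. The use of random phases to obtain stretching in a standard map is close to \cite{BXY}. Summing commutators over scales, as in the proof of Theorem 1, appears in \cite{HSSS}. The resulting splitting of trajectories is the spontaneous stochasticity of \cite{BGK}.

Our fields are not claimed to solve the Euler equations. Whether Delort's solutions have unique flows remains open, but this cannot follow from the sign, mass and energy bounds alone.

\section{Proofs}

\noindent{\bf 3.1. Proof of Theorem 1}

\medskip\noindent
Assume $|\theta|\leq1$ and $|h''|\leq1$. Since $u\in L^1_{loc}$, we have $\sigma_\en\to0$ in $L^1_{loc}$, so (\ref{filt}) gives $Z_{h,\en}\to Z_h$ in distributions. Put
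$$q_\en=|(\nabla\varphi)_\en*\theta|^2+|(x\varphi)_\en*\theta|^2,$$
where the kernels are rescaled with fixed $L^1$ norm. Split $K$ by a smooth cutoff at distance $\en$. Estimate the near part of $u$ in absolute value, and expand the far part to first order about $x$. The constant term drops out of $\sigma_\en$, and the linear term produces $\en(x\varphi)_\en*\theta$. Hence
\begin{equation}
|Z_{h,\en}(t,x)|\leq C\int\Big[\frac{\en}{(|x-y|+\en)^3}+\frac{q_\en(t,x)}{(|x-y|+\en)^2}\Big]|\om_t|(dy).\label{point}
\end{equation}
Both kernels in $q_\en$ have mean zero and compact support. By Plancherel's theorem,
\begin{equation}\int_0^R\!\int_{B(y,R)}q_\en\,dx\,\frac{d\en}\en\leq CR^2.\label{carl}\end{equation}

Let $\phi$ be a test function and fix $(t,y)$. Integrate the bracket in (\ref{point}) against $|\phi|\,dx$, and average over $\en\in[2^{-2J},2^{-J}]$ with respect to $d\en/\en$. The first term is a multiple of an approximate identity. For the second, (\ref{carl}) shows that the region $|x-y|+\en\sim2^{-j}$, $0\leq j\leq2J$, contributes at most $CJ^{-1}\sup_{B(y,2^{-j})}|\phi(t,\cdot)|$. Larger distances contribute at most $C_\phi/J$. The result is thus uniformly bounded, and its upper limit as $J\to\infty$ is at most $C|\phi(t,y)|$. This proves $|Z_h|\leq C|\om_t|\,dt$.

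For fixed $\theta$, the expression $Z_{h,\en}$ is linear in $u$. If $\om'$ is smooth and compactly supported, then $K*\om'$ is Lipschitz and contributes $O(q_\en^{1/2})$, which tends to zero in $L^1_{loc}$. So we may replace $\om$ by $\om-\om'$ in the bound. Now let $\om'$ tend in $L^1$ to the absolutely continuous part of $\om$. $\Box$

\bigskip\noindent{\bf 3.2. Proof of Theorem 2}

\medskip\noindent
We write $u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ with $\psi=\frac1{2\pi}\log|\cdot|*\om$. The constant velocity $w$ has stream function $x\wedge w=x_1w_2-x_2w_1$. Let $k$ be a large integer, and set
$$a=k^{-200},\quad\ka=a^{5/2},\quad\mu=a^{29/10},\quad L=a^{-4},\quad\lambda=L^5,$$
$$\ell_n=a\lambda^{-n},\qquad r_n=L^2\ell_n,\qquad T=\frac\pi{2\ka}.$$
We first construct smooth sheets with $N$ levels of ripples, for $0\leq t\leq T+1$. The constants $C,c$, and those in $O(\cdot)$, are independent of $k$ and $N$. Constants $C_k$ may depend on $k$ only.

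\medskip\noindent{\it The ripples.} Fix $c_1,c_2\in C_c^\infty(0,1)$ with $\int c_1c_2'=1$, and extend them with period one. A ripple has an age $s\in[0,1/\ka)$. The intervals between consecutive integer ages are its {\it cycles}. During a cycle let
\begin{equation}G(\xi,y,s)=a\big[c_1(s)e^{-y}\cos\xi+c_2(s)e^{-my}\sin(m\xi+\alpha)\big].\label{G}\end{equation}
In a {\it shear cycle}, $m=1$ and $\alpha=0$. In a {\it kick cycle}, $m=2$. A {\it round} consists of $k^{-10}a^{-2}$ kick cycles with a common phase $\alpha\in\frac\pi4{\mathbb Z}$, followed by $k^{11}a^{-2}$ shear cycles. The ripple is {\it active} for $k$ rounds, until an age $s_*\leq2k^{12}a^{-2}\ll1/\ka$. Afterwards $G=0$. Its profile is
$$H(\xi,s)=\chi(\xi/L)\,G(\xi,0,s),$$
where $0\leq\chi\leq1$ is smooth, equal to one on $[-2,2]$ and supported in $[-3,3]$. Each ripple $i$ also has a level $n\in\{1,\dots,N\}$, a center $x_i$ and a fixed positively oriented orthonormal frame $(e_i,\nu_i)$.

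Let $z_0$ parametrize, clockwise, the circle $\Ga_0$ about the origin with radius $\rho=(1-\ka t/\pi)^{1/2}$. Given finitely many ripples, define curves $\Ga_n$ inductively by
\begin{equation}z_n=z_{n-1}+\ell_nH_\xi(\xi,s_i)\,\nu_i,\qquad\xi=(z_{n-1}-x_i)\cdot e_i/\ell_n,\label{curve}\end{equation}
within distance $4L\ell_n$ of an active ripple $i$ of level $n$, and by $z_n=z_{n-1}$ elsewhere. The configuration is {\it admissible} if the following hold at every level $n$.
\begin{itemize}
\item[(A1)] Each $x_i$ is at distance less than $3\ell_n$ from $\Ga_{n-1}$, and $\nu_i$ differs by less than $L^{-3}$ from the outer normal at the nearest point.
\item[(A2)] Distinct centers are more than $L\ell_n/2$ apart, and more than $19L\ell_n$ apart if both ripples are active.
\end{itemize}
Put $\Ga=\Ga_N$, so that $\Ga_n=\Ga$ for $n\geq N$. Its exterior is $\Omega^+$ and its interior is $\Omega^-$.

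The step (\ref{curve}) moves points by $O(a\ell_n)$ and turns tangents by $O(a)$. By induction, $\Ga_n$ is a smooth Jordan curve with curvature at most $Ca/\ell_n$, and it meets each disc of radius $10\ell_n$ centered on it in a single arc. Consequently, for $z\in\Ga$ and $\ell_{n+1}\leq r\leq\ell_n$, the set $\Ga\cap B(z,r)$ lies in a strip through $z$, parallel to $\Ga_n$, of half-width $\beta(r)r$, where
\begin{equation}\beta(r)=Ca\,(r/\ell_n+\ell_{n+1}/r).\label{flat}\end{equation}
The two parts of the disc outside the strip lie on opposite sides of $\Ga$. A function is called {\it $D$-linear at $(z,r)$} if, on $\Ga\cap B(z,r)$, it is within $Dr$ of an affine function of the coordinate along the strip.

\begin{Lm}\label{harm}
Let $z\in\Ga$ and $\lambda^{-2}r\leq r'\leq r\leq\ell_0$, and let $\beta$ be the maximum of (\ref{flat}) on $[r',r]$. Let $\Omega$ be $\Omega^+$ or $\Omega^-$. Suppose that $\phi$ is harmonic in $\Omega\cap B(z,r)$ and continuous on the closure, that $|\phi|\leq Mr$, and that $\phi$ is $D$-linear at $z$ for all radii in $[r',r]$. Then there is an affine $P$ with $|\nabla P|\leq C(M+D\log\lambda)$ and
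$$|\phi-P|\leq C\big[(r'/r)^{1/2}M+\beta M+D\big]r'\quad\mbox{in }\Omega\cap B(z,r').$$
\end{Lm}

\noindent{\it Proof:} We first reduce the radius by a fixed factor $\vartheta$. Normalize so that $z=0$, $r=1$, the strip is $|y|\leq\beta$, and $\Omega$ lies above it. Subtracting an affine function, we have $|\phi|\leq D$ on $\Ga$ and $|\phi|\leq M_1=C(M+D)$ in $\Omega$. Compare $\phi$ with the harmonic measure of the circular boundary of $B(0,1)\cap\{y>-\beta\}$. This gives $|\phi|\leq D+CM_1(y+\beta)$ in $\Omega\cap B(0,3/4)$.

On the upper half-disc of radius $1/2$ about $(0,\beta)$, it follows that $\phi$ is within $D+C\beta M_1$ of a harmonic function that is bounded by $M_1$ and vanishes on the diameter. By reflection there is $c'$ with $|c'|\leq CM_1$ and
$$|\phi-c'y|\leq C(\vartheta^2+\beta)M_1+CD\quad\mbox{in }\Omega\cap B(0,\vartheta).$$

Fix $\vartheta$ small and iterate. Let $M_j$ be the error divided by the radius after $j$ steps, and let $S$ be the largest slope of the accumulated affine functions. Subtracting such a function increases $D$ by at most $\beta S$. Hence
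$$M_{j+1}\leq\vartheta^{1/2}M_j+C(D+\beta S).$$
There are at most $C\log\lambda$ steps, so $S\leq CM+C(D+\beta S)\log\lambda$. Since $\beta\log\lambda\ll1$, both claims follow. $\Box$

\medskip\noindent{\it The strength of the sheet.} Suppose the ripples move and age according to
\begin{equation}\dot x_i=w_i,\qquad\dot s_i=\ga_i/\ell_n,\label{ode}\end{equation}
where $w_i,\ga_i$ are for now arbitrary. Let $f_n^w$ be the outward normal velocity of $\Ga_n$ in a frame moving with velocity $w$, so that $f_n^w|dz_n|=dz_n\wedge(\dot z_n-w)$.

If $z_{n-1}=x_i+Xe_i+Y\nu_i$, then $f^{w_i}_{n-1}|dz_{n-1}|=\dot Y\,dX-\dot X\,dY$. Adding $\ell_nH_\xi(X/\ell_n,s_i)$ to $Y$ adds $\ga_iH_{\xi s}\,dX$ to this form, because the two terms with $H_{\xi\xi}$ cancel. Thus
\begin{equation}
f_n^w|dz_n|=f_{n-1}^w|dz_{n-1}|+dR_n^w,\qquad R_n^w=\ga_i\ell_nH_s+(z_n-z_{n-1})\wedge(w_i-w),\label{R}
\end{equation}
with $R_n^w=0$ away from the active ripples.

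We place the vorticity on $\Ga$ and impose the {\it emission law}: the outward flux of fluid relative to $\Ga$ equals $\ka\om$. That is,
\begin{equation}d\psi=f_N^0|dz_N|+\ka\om\quad\mbox{along }\Ga.\label{law}\end{equation}
For the density of $\om$ in the parameter of the curve, the operator in (\ref{law}) is $\frac12{\cal H}-\ka$ plus a smoothing operator, where ${\cal H}$ is the periodic Hilbert transform. It is therefore Fredholm of index zero in every Sobolev space. An element of its kernel has zero mass and satisfies $-\ka\int|\nabla\psi|^2=\ka\int\psi\,d\om=\oint\psi\,d\psi=0$, so it vanishes.

Hence (\ref{law}) has a unique solution. Its density is smooth and depends smoothly on the data, and $\psi$ is smooth up to each side of $\Ga$. Integrating (\ref{law}) and using (\ref{R}) gives $\om(\Ga)=1$. For every $n$ and $w$ we also have
\begin{equation}d(\psi-z_N\wedge w)=f_n^w|dz_n|+\sum_{m>n}dR_m^w+\ka\om.\label{data}\end{equation}

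We close the system by requiring, for each ripple of level $n$,
\begin{equation}
w_i=u(x_i+r_n\nu_i),\qquad\ga_i=\nu_i\cdot\big[\nabla\psi(x_i+r_n\nu_i)-\nabla\psi(x_i-r_n\nu_i)\big].\label{feed}
\end{equation}
For a fixed configuration, (\ref{feed}) is a finite square system of linear equations for the $(w_i,\ga_i)$.

Call $\psi$ {\it $b$-regular} if $\om\geq0$ and, for all $z\in\Ga$ and $r\leq\ell_0$, there are affine functions $P^\pm$ such that
$$\ga(z,r):=|\nabla P^+-\nabla P^-|>0,\qquad|\psi-P^\pm|\leq b\,\ga(z,r)\,r\quad\mbox{in }\Omega^\pm\cap B(z,r).$$
We write $w(z,r)=\nabla^\perp P^+$ for the corresponding outer velocity.

\begin{Lm}\label{improve}
There is an absolute constant $C_0$ such that, for $b=C_0a$ and $k$ large, every $b$-regular solution of (\ref{law}), (\ref{feed}) is $b/2$-regular.
\end{Lm}

\noindent{\it Proof:} The constants below do not depend on $C_0$, provided $k$ is large in terms of $C_0$.

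{\it Step 1: slow variation.} Compare the affine approximations on overlapping discs of comparable radii. This shows that $w$ and $\ga$ change by $O(b\ga)$ from one disc to the next. Since $b\log\lambda\ll\sqrt a$, a chain of such discs gives
\begin{equation}|w(z',r')-w(z,r)|+|\ga(z',r')-\ga(z,r)|\leq\sqrt a\,\ga(z,r)\label{slow}\end{equation}
whenever $|z-z'|\leq10r$ and $\lambda^{-2}r\leq r'\leq r$.

Let $\ga=\ga(z,r)$, and let $y$ be the outward coordinate across the strip. Since $|P^+-P^-|\leq2b\ga r$ on $\Ga$, we have $\psi=P^+\pm\ga\max(-y,0)+O(b\ga r)$ in $B(z,r)$. Test $\Delta\psi=\om\geq0$ against cutoffs that bound the indicator of an arc from above and below, with transitions of width $\sqrt b\,r$ along the strip. Their Laplacians have $L^1$ norm $O(b^{-1/2})$. We find that the sign is $+$, and that
\begin{equation}\om(I)=\ga|I|+O(\sqrt b\,\ga r)\label{mass}\end{equation}
for arcs $I\subset B(z,r/2)$, where $|I|$ is the distance between the endpoints. By subdivision, (\ref{mass}) holds for arcs in $B(z,2r)$.

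By interior gradient estimates and (A1), the pair $(w_i,\ga_i)$ of a ripple of level $m$ is within $O(b\ga)$ of $(w,\ga)(z,2r_m)$, for $z$ near $x_i$. By (\ref{slow}), for $z\in\Ga$ and on the arc within $2\ell_n$ of $z$,
\begin{equation}\sum_{m>n}|R_m^w|\leq Ca\ell_{n+1}\big(\ga(z,\ell_n)+|w-w(z,\ell_n)|\big).\label{fine}\end{equation}

{\it Step 2: the largest scale.} Since $\om$ is a probability measure, $\ga(z,\ell_0)+|w(z,\ell_0)|\leq C/\ell_0$. By (\ref{data}) and (\ref{fine}) with $n=0$ and $w=0$, the oscillation of $\psi$ on $\Ga$ is $O(\ka)$. The maximum principle on each side gives
\begin{equation}\psi=\frac1{2\pi}\log\max(|x|,\rho)+{\rm const}+O(\ka).\label{top}\end{equation}
Therefore $c\leq\ga(z,\ell_0)\leq C$ and $|w(z,\ell_0)|\leq C$. With (\ref{slow}) this yields
\begin{equation}
cr^{\sqrt a}\leq\ga(z,r)\leq Cr^{-\sqrt a},\qquad \ga(z,\ell_n)^{\pm1}+|w(z,\ell_n)|\leq C2^n.\label{size}
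\end{equation}

{\it Step 3: the coarser curves.} Let $\ga=\ga(z,\ell_n)$ and $|w-w(z,\ell_n)|\leq\ga$. We claim that, on $\Ga_n$ within $2\ell_n$ of $z$,
\begin{equation}|\partial_lf_n^w|\leq Ca\ga/\ell_n,\qquad|f_n^w|\leq2\ga,\label{coarse}\end{equation}
where $l$ is arclength. The second bound follows from the first by integrating (\ref{data}) over an arc of length $\ell_n$ about $z$.

We prove the first bound by induction. It holds for the circle by Step 2. A change of $w$ by $O(\ga)$ changes $\partial_lf_n^w$ by $O(\ga)$ times the curvature, so we may choose $w$ conveniently. Away from the active ripples, $f_n^w=f_{n-1}^w$. On an active ripple take $w=w_i$, so that
$$f_n^{w}=f_{n-1}^{w}\frac{|dz_{n-1}|}{|dz_n|}+\ga_iH_{\xi s}\frac{dX}{|dz_n|}.$$
Both quotients are close to one and have derivatives $O(a/\ell_n)$. By (\ref{coarse}) at level $n-1$, we obtain the claim. The previous constant enters only with a factor $O(1/\lambda)$, so the induction closes.

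{\it Step 4: improvement.} By (\ref{data}) and (\ref{mass}), (\ref{fine}), (\ref{coarse}), both functions $\psi-P^\pm$ chosen at $(z,r)$ are $Ca\ga$-linear at all radii in $[r/\lambda,r]$. For $P^-$ we also use (\ref{flat}). Apply Lemma \ref{harm} on each side, with $M=b\ga$ and $r'=\vartheta r$. The slopes change by a small fraction of $\ga$. So the regularity condition holds at radius $\vartheta r$ with constant $C(\vartheta^{1/2}b+a)$. For radii in $[\vartheta\ell_0,\ell_0]$ it holds with constant $Ca$, by (\ref{top}) and $\ka\leq\vartheta a^2$. Choose $\vartheta$ small and then $C_0$ large. $\Box$

\begin{Lm}\label{solve}
For every admissible configuration the system (\ref{feed}) is nonsingular. Its solution is $b/2$-regular, and the density of $\om$ is strictly positive.
\end{Lm}

\noindent{\it Proof:} Switch on the levels one after another, coarsest first, by multiplying their profiles by a factor that runs from $0$ to $1$. Lemma \ref{improve} applies throughout. At the start $\psi$ is radial and $b/2$-regular.

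A $b/2$-regular solution has positive density, since (\ref{mass}) and (\ref{size}) rule out a zero of a smooth density. Solutions for nearby data are then $b$-regular. For small radii this follows from Taylor expansion on each side, and for the remaining radii from continuity. By Lemma \ref{improve}, $b/2$-regularity is thus an open condition on solutions of (\ref{law}), (\ref{feed}). It is closed by (\ref{size}). The unknowns $(w_i,\ga_i)$ of regular solutions are bounded, because $\om$ is a probability measure.

Suppose the system had a regular solution and a nontrivial kernel. There would be a whole line of solutions, all regular by connectedness, contrary to boundedness. So the system is nonsingular wherever it has a regular solution, and that solution continues along the entire deformation. $\Box$

\medskip\noindent{\it The velocity near the sheet.} Let $d_n$ be the signed distance to $\Ga_n$, positive outside. For $n\geq1$, the {\it $n$-th layer} is the set where $d_n\geq L\ell_{n+1}$ and $d_{n-1}\leq L\ell_n$. Every point of $\Omega^+$ either lies in a layer or has $d_0\geq L\ell_1$.

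A point $x$ of the $n$-th layer {\it meets} an active ripple of level $n$ if $|x-x_i|\leq8L\ell_n$. It meets at most one. We use the variables
$$\xi=(x-x_i)\cdot e_i/\ell_n,\qquad y=d_{n-1}/\ell_n,\qquad\varrho=d_n/\ell_n,\qquad A=\chi(\xi/L).$$
Let ${\cal P}$ denote bounded harmonic extension of the trace on $y=0$. Treating $A$ as a constant, define
\begin{equation}\Psi=AG_s-A^2{\cal P}[G_\xi G_{ys}],\qquad U=\nabla^\perp\Psi,\label{model}\end{equation}
with components in the frame $(e_i,\nu_i)$. If $x$ meets no ripple, put $U=0$. The field $U$ and its derivatives are $O(ae^{-y})$ for $y\geq-1$. Taylor expansion gives
\begin{equation}\Psi\big(\xi,AG_\xi(\xi,0,s),s\big)=AG_s(\xi,0,s)+O(a^3)\quad\mbox{in }C^1_\xi.\label{match}\end{equation}

\begin{Lm}\label{vel}
Let $n\geq1$, $z\in\Ga$ and $\ga=\ga(z,r_n)$. There is a vector $w$ with the following properties.

(a) Ripples of level $n$ within $r_n$ of $z$ have $w_i=w+O(a^3\ga)$ and $\ga_i=\ga+O(\sqrt a\,\ga)$. Moreover $f_{n-1}^w=-\ka\ga+O(a^3\ga)$ in $B(z,2r_n)$.

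(b) Let $x$ lie in the $n$-th layer, let $z$ be a nearest point of $\Ga$, and let $|x'-x|\leq\ell_{n+1}$. With $U,\nabla U$ evaluated at $x$,
$$u(x)=w+\ga_iU+O(\mu\ga),\qquad\ell_n\nabla u(x')=\ga_i\nabla U+O(\mu\ga/\varrho).$$

(c) If also $\varrho\leq1$, then $(\partial_t+u\cdot\nabla)d_n=\ga\,(\ka+O(\mu+a\varrho))$ at $x$.
\end{Lm}

\noindent{\it Proof:} (a) For radii between $r_n$ and $L^4\ell_n=\ell_{n-1}/L$ we have $\beta\leq Ca/L$. Take $P^+$ at the largest of these radii and use (\ref{data}) at level $n-1$. By (\ref{mass}), (\ref{fine}) and (\ref{coarse}), the function $\psi-P^+$ is $D$-linear at all these radii, with
$$D=C(a/L+\ka\sqrt a)\ga\leq Ca^3\ga.$$
Lemma \ref{harm} gives a vector $w$ such that
\begin{equation}\psi=x\wedge w+{\rm const}+O(a^3\ga r_n)\quad\mbox{in }\Omega^+\cap B(z,4r_n).\label{quiet}\end{equation}
This implies the estimate of $w_i$. That of $\ga_i$ follows from Step 1 above. Now integrate (\ref{data}) over an arc of length $r_n$, using (\ref{quiet}) and (\ref{mass}). This gives the asserted value for the mean of $f^w_{n-1}$, and (\ref{coarse}) makes it pointwise.

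(b) Suppose $x$ meets ripple $i$. The other case is the same with $\Psi=0$. By (a) we may take $w=w_i$. Let $\xi_0$ be the $\xi$-coordinate of $z$. For the moment, freeze $A$ at $\chi(\xi_0/L)$ and use Cartesian coordinates along $(e_i,\nu_i)$, in units of $\ell_n$, in which $\Ga_{n-1}$ passes through $(\xi_0,0)$. In $B(z,r_n)$ this curve has slope $O(L^{-3})$.

On $\Ga_n\cap B(z,r_n)$, the function $R_n^w-\ga_i\ell_n\Psi$ differs from its value at $\xi_0$ by
\begin{equation}O(a^3\ga\ell_n|\xi-\xi_0|).\label{mis}\end{equation}
Indeed, for $|\xi-\xi_0|\leq L$ only ripple $i$ is present, and (\ref{mis}) follows from (\ref{match}). Freezing $A$ and neglecting the slope produce errors of order $L^{-1}$ in place of $a^3$. Near $\xi_0$ the corresponding bound holds for the derivative. For $|\xi-\xi_0|\geq L$, both terms are $O(a\ga\ell_n)$, which suffices.

Consider (\ref{data}) at level $n-1$ on $B(z,r)$, where $L\ell_{n+1}\leq r\leq r_n$. By (a), (\ref{slow}) and (\ref{mass}), the primitives of $f^w_{n-1}|dz_{n-1}|$ and $\ka\om$ cancel up to a constant and $O(a^3\ga r)$. The levels above $n$ contribute $O(a\ga\ell_{n+1})$, which is smaller. Thus the harmonic function
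$$\phi=\psi-x\wedge w-\ga_i\ell_n\Psi-{\rm const}$$
is $Ca^3\ga$-linear at all these radii. By (\ref{quiet}) it is $O(a^3\ga r_n)$ in $\Omega^+\cap B(z,r_n)$.

Apply Lemma \ref{harm} with $r'=2d$, where $d=|x-z|$ is comparable to $\varrho\ell_n$. Interior estimates give $|\nabla\phi|+d|\nabla^2\phi|\leq Ca^3\ga\log\lambda\leq\mu\ga$ in $B(x,d/2)$. Returning to the stated values of $A$ and $y$, and from $x'$ to $x$, changes $U$ and $\nabla U$ by $O(aL^{-1}e^{-y/2})$. This proves (b).

(c) Let $\nu$ be the normal at the nearest point of $\Ga_n$. By (\ref{R}), part (a) and the derivative form of (\ref{mis}), we have $f_n^w=\ga_iU\cdot\nu-\ka\ga+O(a^3\ga)$ there. Between this point and $x$, the field $U$ changes by $O(a\varrho)$. Now use (b). $\Box$

\medskip\noindent{\it The evolution.} We start with no ripples and use the following rules.
\begin{itemize}
\item Ripples evolve by (\ref{ode}) and (\ref{feed}), and are deleted at age $1/\ka$.
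\item Let $n\leq N$. Suppose a point of $\Ga_{n-1}$ is at distance at least $L\ell_n$ from all ripples of level $n$, and at least $20L\ell_n$ from the active ones. Then a ripple of age zero is born at once at such a point, with the tangent and normal as its frame. This is repeated until no such point remains.
\item At the start of each round, its phase is drawn uniformly from the eight possible values, independently of the past.
\end{itemize}
Births and deletions do not alter the sheet, since $H$ vanishes near those ages.

Admissibility is preserved. By Lemma \ref{vel}(a), a center moves at most $2\ell_n$ away from $\Ga_{n-1}$ in its lifetime, and nearby centers move relative to each other by $O(\sqrt a\,\ell_n)$. The normal at the nearest point of $\Ga_{n-1}$ turns at the rate $O(|\partial_lf_{n-1}^{w_i}|)$. By (\ref{coarse}) it turns by $O(1/(\ka\lambda))\ll L^{-3}$ in total.

By (\ref{size}), lifetimes are bounded below for fixed $N$. So there are finitely many events and finitely many random outcomes, and the evolution exists on $[0,T+1]$. The velocity is divergence-free and smooth on each side of $\Ga$. By Lemma \ref{solve}, trajectories cross $\Ga$ transversally and only outward. The flow is therefore well defined and preserves area.

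\begin{Lm}\label{cycle}
Uniformly for initial points with $y\geq0$, the flow map of $U$ over one cycle is ${\rm id}+a^2A^2\nabla^\perp F+O(a^3)$ in $C^1$. Here $F=e^{-2y}$ for a shear cycle, and for a kick cycle
$$F=-q(y)\cos(\xi+\alpha),\qquad q(y)=2(e^{-y}-e^{-3y}).$$
\end{Lm}

\noindent{\it Proof:} Write (\ref{G}) as $a(c_1g_1+c_2g_2)$ and perform two Picard iterations. The first-order term integrates to zero. Since $\int c_1c_2'=1$, the term $AG_s$ contributes at second order $a^2A^2$ times the Lie bracket $[\nabla^\perp g_1,\nabla^\perp g_2]=\nabla^\perp J$, where
$$J=\partial_\xi g_1\,\partial_yg_2-\partial_yg_1\,\partial_\xi g_2=me^{-(m+1)y}\cos((m-1)\xi+\alpha).$$
The second term of (\ref{model}) integrates to $-a^2A^2{\cal P}[J]$. Hence $F=J-{\cal P}[J]$, up to a constant. $\Box$

\medskip
For a trajectory $X$ in the $n$-th layer we use the {\it clock} $ds=\ga\,dt/\ell_n$. Here $\ga=\ga_i$ while $X$ meets ripple $i$, and $\ga=\om_t(B(X,r_n))/(2r_n)$ otherwise. By (\ref{mass}) and Lemma \ref{vel}, nearby ripples of level $n$ age at the rate $1+O(\sqrt a)$ on this clock, and
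\begin{equation}\frac d{ds}(\xi,y)=U+(0,\ka)+O(\mu).\label{traj}\end{equation}

\begin{Prop}\label{escape}
For every outcome and every trajectory in the $n$-th layer:

(a) In a clock interval of length $3/\ka$ it meets at most $C$ ripples. If $n\leq N$, at least one of them has its whole active life in the interval, with $A=1$ throughout.

(b) $\varrho(s)=(\varrho(0)+\ka s)(1+O(k^{-9}))$. The trajectory leaves through $y=L$ and never returns.

(c) It stays in the layer for a time at most $4^{-n}$. A full crossing takes a time at least $\ell_n^2$.
\end{Prop}

\noindent{\it Proof:} (a) Stop the interval if the particle drifts a distance $L\ell_n$ relative to the velocity $w$ of Lemma \ref{vel}. Nearby ripples drift by only $O(\sqrt a\,\ell_n)$. They are separated as in (A2), and each lives for a clock time at least $1/(2\ka)$. Hence at most $C$ of them come within $30L\ell_n$ of the particle. By Lemma \ref{cycle} and (\ref{traj}), each displaces it by $O(k^{12}\ell_n)$. This is much less than $L\ell_n$, so the interval is never stopped.

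The active lives of these ripples occupy a clock time $O(s_*)\ll1/\ka$. So at some instant in the last third of the interval, no active ripple is within $20L\ell_n$ of the nearest point of $\Ga_{n-1}$. By the birth rule, some ripple is then within $L\ell_n$ of that point. It was born during the interval, its active life is over, and it had $|\xi|\leq2L$ throughout.

(b) When no ripple is met, $dy/ds=\ka+O(\mu)$. Over a shear cycle, $y$ increases by $\ka+O(\mu)$. A kick cycle adds a further $O(a^2\min(y,1))$. Each ripple has $k^{-9}a^{-2}$ kick cycles, and at most $C(1+\ka s)$ ripples are met by clock time $s$.

We always have $\varrho=y+O(a)$. When $y\leq1$, we have $\varrho=y$ at the ends of cycles and whenever no ripple is met. Within a cycle we use Lemma \ref{vel}(c) if $\varrho\leq1$, and $|U|\leq Ca$ otherwise. Summing these increments proves the formula. On $y=L$, (\ref{traj}) gives $dy/ds>0$, which excludes a return.

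(c) A full crossing takes a clock time comparable to $L/\ka$. Now use (\ref{size}). $\Box$

\medskip
For a particle emitted at a time $\tau\leq T$, let $\tau_n$ be the time at which it leaves the $n$-th layer. Then $\tau+\ell_n^2\leq\tau_n\leq\tau+2^{-n}$. Let ${\cal F}_n$ record the phases drawn up to time $\tau_n$.

\begin{Prop}\label{sep}
There is $p=p(k)>0$ with the following property. Let $X,X'$ be the trajectories of two fixed initial points, put $\zeta=X'-X$, and let $2\leq n\leq N$. On the event that $X$ is emitted by time $T$ and $|\zeta(\tau_n)|\geq\ell_n^4$,
$$\E\big[\,|\zeta(\tau_1)|^{-p}\,\big|\,{\cal F}_n\big]\leq C_k.$$
\end{Prop}

\noindent{\it Proof:} We first study the crossing of one layer, of any index $n\leq N$. While $|\zeta|\leq\ell_{n+1}$, Lemma \ref{vel} gives
\begin{equation}\frac{d\zeta}{ds}=\big(\nabla U+O(\mu/\varrho)\big)\zeta.\label{lin}\end{equation}
By Proposition \ref{escape}, the error term integrates to $O(\mu\ka^{-1}\log\lambda)\leq k^{-79}$. A ripple met at height $\varrho$ contributes $O(as_*e^{-\varrho})=O(k^{212}e^{-\varrho})$ to $\int|\nabla U|\,ds$. So the norm of the matrix in (\ref{lin}) integrates to at most $\Lambda:=k^{213}$. The ripples met above height $300\log k$ contribute at most $1$. There are at most $C\log k$ others.

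Put $D_n=\log(\ell_n/|\zeta(\tau_n)|)$. If $D_{n+1}<\Lambda$, these bounds give $D_n\leq3\Lambda$. Assume now that $D_{n+1}\geq\Lambda$. Then (\ref{lin}) holds during the whole crossing, and $|D_n-D_{n+1}|\leq2\Lambda$.

Consider one ripple, and fix $y$ and $A$ at their values at the start of its first complete round during the crossing. During its active life $y$ changes by $O(k^{-9})$ and $A$ by $O(k^{12}/L)$. The latter change is absorbed in the error terms. By Lemma \ref{cycle}, each cycle multiplies $\zeta$ by $I+a^2A^2\nabla\nabla^\perp F$, up to errors whose sum over all cycles is $O(k^{-79})$. Set
$$S=4k^{11}A^2e^{-2y},\qquad\bar S=\max(S,1),\qquad Q=k^{-10}A^2q(y)\bar S\leq Ck.$$
We multiply the matrices of the kick cycles and then those of the shear cycles. In the coordinates $v=(\zeta\cdot e_i,\bar S\,\zeta\cdot\nu_i)$, a round acts by
\begin{equation}v_2'=v_2+Q\cos(\xi+\alpha)\,v_1,\qquad v_1'=v_1-(S/\bar S)\,v_2',\label{std}\end{equation}
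with error $O(k^{-8}|v|)$. Here $\xi$ is the position at the start of the round, which is determined before $\alpha$ is drawn.

If $Q\leq1$, a round changes $\log|v|$ by $O(1)$. If $Q>1$, then $S=\bar S$, and we use the norm $\|v\|=\max(Q|v_1|,|v_2|)$. Inverting (\ref{std}) shows that always $\|v'\|\geq\|v\|/(3Q)$, so the error is negligible. Moreover
$$v_1'=(v_1-v_2)-Qv_1\cos(\xi+\alpha),\qquad\max(|v_1-v_2|,Q|v_1|)\geq\|v\|/2.$$
The values of an affine function at any three vertices of a regular octagon control its coefficients. Hence $|v_1'|\geq c\|v\|$, and so $\|v'\|\geq cQ\|v\|$, for at least six of the eight phases. The expected increase of $\log\|v\|$ in a round is therefore at least $\frac12\log Q-C$.

Passing between these norms and $|\zeta|$ costs $O(\log k)$ in the logarithm, and so does an incomplete round. Conditionally on the past, a complete active life thus increases $\log|\zeta|$ on average by at least $k(\frac12\log_+Q-C)$. A life already in progress at time $\tau_{n+1}$ contributes at least $-Ck$.

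By Proposition \ref{escape}, for every outcome at least $c\log k$ complete lives have $A=1$ and $1\leq y\leq\frac16\log k$. For these, $Q\geq\sqrt k$. Summing the conditional expectations over the ripples met, we obtain
$$\E[D_n-D_{n+1}\,|\,{\cal F}_{n+1}]\leq\log\lambda-ck\log^2k+Ck\log k\leq-k.$$

Take $p=k/(8\Lambda^2)$, and use $e^x\leq1+x+x^2$ for $|x|\leq1$. Combining the two cases,
$$\E[e^{pD_n}\,|\,{\cal F}_{n+1}]\leq e^{-pk/2}e^{pD_{n+1}}+e^{3p\Lambda}.$$
At the starting level the hypothesis gives $D_n\leq3\log(1/\ell_n)\leq k(n-1)/2$. Iterating down to $D_1$ proves the claim. $\Box$

\medskip\noindent{\it Proof of Theorem 2:} Fix $k$ large, with $\sqrt a\leq\delta$.

{\it Step 1: passage to the limit.} To each particle emitted at a time $\tau\leq T$ assign the pair $(\tau,Y)$, where $Y(t)=X(\max(t,\tau))$ for $0\leq t\leq T+1$. Let $\eta^N$ be the image of Lebesgue measure, and let $\Pi(\tau,Y)=(\tau,Y(\tau))$ be the point of emission. The emission law says that
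\begin{equation}\Pi_\#\eta^N=\ka\,\om_t^N\,dt\quad\mbox{on }[0,T]\times\R^2.\label{push}\end{equation}

The speed in the $n$-th layer is $O(2^n)$. So by Proposition \ref{escape}(c), all pairs $(\tau,Y)$ lie in a fixed compact set. Along a subsequence, the random measures $(\om^N,\eta^N)$ converge in law. By Skorokhod's representation we may take the convergence to be almost sure. The limit $(\om,\eta)$ satisfies (\ref{push}). By (\ref{mass}) and (\ref{size}), $u=K*\om$ belongs to ${\cal V}_\delta$.

{\it Step 2: the limiting trajectories.} Every $(\tau,Y)\in\supp\eta$ is a limit of pairs of the approximating flows. By Proposition \ref{escape}, for each $\en>0$ the measure $\om$ vanishes in a tube around the graph of $Y$ over $t>\tau+\en$. In a thinner tube, $u$ and the approximating velocities are uniformly Lipschitz in $x$, and the Biot-Savart integrals converge after integration in time. So $Y$ is an integral curve of $u$ after time $\tau$. Any integral curve which meets it at a time $t>\tau$ coincides with it on $[\tau,t]$.

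Since $\Pi(\tau,Y)$ lies in the space-time support of $\om$, the time $\tau$ is the last at which $Y$ meets that support. Hence the evaluation map ${\rm ev}_t(\tau,Y)=Y(t)$ is injective on $\supp\eta\cap\{\tau<t\}$.

For $t\leq T$, the map ${\rm ev}_t$ carries $\eta|_{\{0<\tau<t\}}$ to Lebesgue measure on its image. To see this, fix $(\tau,Y)$ in the support with $0<\tau<t$, and take $\en$ small. For large $N$, all backward trajectories from a small fixed neighborhood of $Y(t)$ stay in the tube until time $\tau+\en$. At that time they are outside the sheet, at a distance which tends to zero with $\en$. By Proposition \ref{escape}, particles that were outside the sheet at time zero are by then at a distance bounded below in terms of $\tau$. So the whole neighborhood consists of emitted particles, and the claim passes to the limit.

{\it Step 3: splitting.} We show that, almost surely, the conditional measures of $\eta$ given $\Pi$ have no atoms. For $n\geq2$, take a continuous partition of unity $\{\phi_j\}$ on $[0,T]\times\bar B(0,2)$. Choose it with at most $C_k\ell_n^{-6}$ elements, whose supports have diameter at most $\ell_n^2$. Put
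$$\eta_j=(\phi_j\circ\Pi)\,\eta,\qquad J_n[\eta]=\sum_j\frac{\eta_j\otimes\eta_j}{m_j},$$
where $m_j$ is the mass of $\eta_j$ and empty terms are omitted. This measure depends weakly continuously on $\eta$.

Consider $J_n[\eta^N]$ with $N\geq n$. The weight it gives to a pair of initial points is determined by time $\tau+\ell_n^2\leq\tau_n$, so it is ${\cal F}_n$-measurable. Since the flow preserves area, the pairs with $|\zeta(\tau_n)|<\ell_n^4$ have weight at most $\pi\ell_n^8$ for each $j$. Proposition \ref{sep} therefore gives
$$\E\,J_n[\eta^N]\big(\|Y-Y'\|_\infty<\en\big)\leq C_k(\en^p+\ell_n^2).$$
By Fatou's lemma the same holds for $\eta$.

The averaging operators defined by $\{\phi_j\}$ are contractions of $L^2(\Pi_\#\eta)$. They converge to the identity on continuous functions, and hence strongly. So $J_n[\eta]$ converges weakly to the measure $J$ that describes two conditionally independent samples given $\Pi$. Thus $\E\,J(\|Y-Y'\|_\infty<\en)\leq C_k\en^p$. Almost surely, $J$ gives no mass to the diagonal, which is the claim. We fix such an outcome.

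{\it Step 4: the scalar.} Rokhlin's theorem \cite{Ro} states that a standard measure space whose conditional measures over a factor are non-atomic is the product of that factor with the unit interval. So there is a measurable function $\upsilon$ such that $(\Pi,\upsilon)$ is an isomorphism of $\eta$ onto $(\ka\om_t\,dt)\otimes{\rm Leb}_{[0,1)}$. Let $g={\rm sign}(\upsilon-\frac12)$. Define
$$\theta(t,Y(t))=g(\tau,Y)\quad\mbox{for }(\tau,Y)\in\supp\eta,\ 0<\tau<t,$$
and $\theta=0$ elsewhere. By Step 2 this is well defined. For $h(0)=0$ and any test function $\phi$ vanishing at $t=T$,
$$\iint h(\theta)(\partial_t\phi+u\cdot\nabla\phi)\,dx\,dt=-\int h(g)\,\phi\circ\Pi\,d\eta=-\ka\,\frac{h(1)+h(-1)}2\iint\phi\,d\om_t\,dt.$$
Taking $h$ to be the identity shows that $\theta$ solves (\ref{tr}) with zero initial data. Reversing time and reflecting the plane gives (\ref{main}). $\Box$

\bigskip\noindent{\bf 3.3. Proof of Theorem 3}

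\medskip\noindent
(i) Let $u$ be the field just constructed, before time reversal. Suppose it has a measure-preserving flow $X$ on $[0,T]$. Consider the points $x$ for which $X(T,x)=Y(T)$ for some $(\tau,Y)\in\supp\eta$ with $0<\tau<T$. By Step 2, this pair is unique, its distribution is $\eta$, and $X(t,x)=Y(t)$ for $t\geq\tau$.

For $r\in[0,1)$, let $\Theta_r$ be the map which fixes $\Pi$ and adds $r$ to $\upsilon$ modulo one. It preserves $\eta$. After time $\tau$, replace the trajectory of $x$ by the curve of $\Theta_r(\tau,Y)$. This curve starts from the same point at the same time, so the result is again an integral curve. At each time $t$, the altered positions have the distribution $({\rm ev}_t)_\#(\eta|_{\{\tau<t\}})$ both before and after the change. We obtain a measure-preserving flow for each $r$. Any two of them differ on a set of measure $\ka T$.

(ii) Use the approximating flows $X^N$ on $[0,T+1]$. Let $x$ be emitted by time $T$. Since area is preserved, all but a fraction $\ell_N^6$ of the points $x'\in B(x,\ell_N)$ satisfy $|\zeta(\tau_N)|\geq\ell_N^4$. By Proposition \ref{sep} there is $\en>0$, independent of $N$, such that for each $N\geq2$ some outcome satisfies
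\begin{equation}
\int_{B(0,1)}\frac1{\pi\ell_N^2}\int_{B(x,\ell_N)}{\bf 1}\big\{\|X^N(\cdot,x)-X^N(\cdot,x')\|_\infty>\en\big\}\,dx'\,dx\geq\frac{\ka T}2.\label{noncomp}
\end{equation}

Each approximating velocity is bounded, divergence-free and in $L^1_tBV_{loc}$. For such a field, the flows of its mollifications converge to its flow locally in measure, uniformly in time \cite{Am}. We may therefore mollify each field so that (\ref{noncomp}) persists with $\ka T/4$ on the right. Mollification preserves positivity, mass and (\ref{morrey}).

If a subsequence of these smooth flows converged locally in measure, the left side of (\ref{noncomp}) would tend to zero along it, by continuity of translations in measure. This is a contradiction. $\Box$

\end{document}
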